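\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tick}{\mathsf{tick}}
\newcommand{\rd}{\mathsf{read}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}

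\title{Explicit $\eps$-Balanced Codes with Quasi-Polylogarithmic Overhead\\ via Hadamard Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider explicit binary linear codes in which all relative distances lie between $\frac{1-\eps}{2}$ and $\frac{1+\eps}{2}$. The Gilbert--Varshamov bound shows that rate $\Omega(\eps^2)$ is possible. Ta-Shma (2017) came within a factor $\eps^{o(1)}$ of this, and Cohen and Cohen (2025) reduced the loss to $2^{\widetilde O(\sqrt{\log(1/\eps)})}$.

We construct such codes with rate $\eps^2\cdot 2^{-\widetilde O((\log\log(1/\eps))^3)}$. Earlier analyses of expander walks give up a constant factor at every step. We avoid this by steering the walk with registers that accumulate quadratic forms in the seed, so that a typical step acts as a Hadamard matrix and loses nothing. The proof also applies to operators, and so it turns arbitrary expanders into almost-Ramanujan expanders with the same overhead.
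\end{abstract}

\section{Introduction}

A central question in coding theory is how to construct binary codes that are as good as random ones. We study it for distances close to $\frac12$. A binary linear code is \emph{$\eps$-balanced} if every two distinct codewords have relative distance in $[\frac{1-\eps}{2},\frac{1+\eps}{2}]$. The Gilbert--Varshamov (GV) argument gives such codes with rate $\Omega(\eps^2)$, and no family has rate above $O(\eps^2\log\frac1\eps)$ \cite{MRRW77,AGHP92}. No explicit family is known to reach rate $\Omega(\eps^2)$.

These codes are equivalent to the $\eps$-biased sets of Naor and Naor \cite{NN93}, a basic tool in derandomization. They are also equivalent to Cayley graphs on $\F_2^k$ whose nontrivial normalized eigenvalues are at most $\eps$ in absolute value.

The classical explicit constructions in dimension $k$ have block length $O(k/\eps^3)$ \cite{ABNNR92} or $O(k^2/\eps^2)$ \cite{AGHP92}. A different approach, due to Rozenman and Wigderson and to Alon (see \cite{Bog12,JMRW25}), starts from a code of constant bias and takes parities along walks in an expander. This gives rate about $\eps^4$. Ta-Shma \cite{TaS17} reached rate $\eps^{2+o(1)}$ using the wide replacement product of \cite{BT11}. Hsieh, Mohanty and Zhang \cite{HMZ26} gave a simpler construction of rate $\eps^{2+o(1)}$ that varies the expander from step to step. The best rate known to us is that of Cohen and Cohen \cite{CC25}, who reuse the registers of the wide replacement product on a Gray-code schedule. Blanc and Doron \cite{BD22} had obtained a comparable rate with a randomized construction.

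Write $L=\log\frac1\eps$, with all logarithms in base $2$. We say that a code of rate $\eps^2/K$ has \emph{overhead} $K$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
\hline
Construction & Logarithm of the overhead\\
\hline
Hsieh--Mohanty--Zhang \cite{HMZ26} & $O(L/\sqrt{\log L})$\\
Ta-Shma \cite{TaS17} & $O(L^{2/3}\log^{1/3}L)$\\
Cohen--Cohen \cite{CC25} & $\widetilde O(\sqrt L)$\\
This work & $O(\log^3 L\cdot\log\log L)$\\
\hline
\end{tabular}
\end{center}

For $0<\eps\le 2^{-16}$, define
\[
  \Lambda(\eps)=\Big(\log\log\frac1\eps\Big)^{3}\cdot\log\log\log\frac1\eps .
\]

\begin{theorem}\label{thm:main}
For every $k\ge1$ and $0<\eps\le2^{-16}$, there is an $\eps$-balanced binary linear code of dimension $k$ and rate at least $\eps^2\cdot2^{-O(\Lambda(\eps))}$. Its generator matrix can be computed deterministically in time $\poly(k,1/\eps)$.
\end{theorem}

In other words, the rate is $\eps^{2+\alpha}$ with $\alpha=\widetilde O(1/L)$, compared with $\alpha=\widetilde O(1/\sqrt L)$ in \cite{CC25}. Theorem~\ref{thm:main} follows from the one-dimensional case of a statement about matrices. For a word $w\in[m]^T$ and matrices $X_1,\dots,X_m$, write $X_w=X_{w_T}\cdots X_{w_1}$.

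\begin{theorem}\label{thm:operator}
Fix $\lambda_0\in(0,1)$. For every $m\ge1$ and $0<\eps\le2^{-16}$, there is a multiset $\calW$ of words in $[m]^T$ with
\[
  |\calW|\le \frac{m}{\eps^2}\cdot 2^{O(\Lambda(\eps))}
  \qquad\text{and}\qquad T\le \log\tfrac1\eps\cdot\poly\big(\log\log\tfrac1\eps\big)
\]
that has the following property. If $X_1,\dots,X_m$ are operators on a finite-dimensional Hilbert space with all $\norm{X_j}\le1$ and $\norm{\E_j X_j}\le\lambda_0$, then
\[
  \Big\lVert\E_{w\in\calW}X_w\Big\rVert\le\eps .
\]
Each word can be computed from its index in time $\poly(\log m,\log\frac1\eps)$. The implied constants depend only on $\lambda_0$.
\end{theorem}

\begin{remark}
Jeronimo, Mittal, Roy and Wigderson \cite{JMRW25} proved this operator statement with $|\calW|=O(m/\eps^{2+o(1)})$ by extending Ta-Shma's analysis. The construction of \cite{HMZ26} does not give almost-optimal amplification for operators, as is noted there.
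\end{remark}

\subsection{Overview}

We first explain why earlier methods stop near $2^{\sqrt L}$. To meet the GV bound, a step that makes one of $q$ choices should shrink the bias by $q^{-1/2}$. A large $q$-regular expander guarantees at best about $2q^{-1/2}$. Over the $2L/\log q$ steps of the walk, this loses a factor $2^{\Omega(L/\log q)}$. The analyses also lose a factor $q^{\Omega(1)}$ in starting the walk, and the product of the two losses is $2^{\Omega(\sqrt L)}$ for every $q$. This spectral obstacle is discussed in both \cite{CC25} and \cite[Section~3.2]{HMZ26}.

\parhead{Hadamard steps.}
Let $q$ be a power of $2$, let $\psi$ be a nontrivial additive character of $\F_q$, and let $\beta\neq0$. The matrix $\big(\frac1q\psi(\beta cc')\big)_{c,c'\in\F_q}$ has norm exactly $q^{-1/2}$, with no extra factor. We arrange for this matrix to supply the decay.

Our walk is steered by a machine with $s\approx\log L$ registers, each holding $n$ elements of $\F_q$. At time $t$, the machine draws a random $c_t\in\F_q$. It then adds a multiple of $c_{t-h}c_t$ to every register entry, where the \emph{lag} $h$ depends on the entry. Occasionally a register is \emph{read}, and its contents are used as edge labels for a walk on a constant-degree expander.

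We analyze the machine in the Fourier basis of the registers. Reading a register can change its frequency arbitrarily. If the frequency is zero both before and after the read, then we are averaging over a truly random walk, and we gain a factor $q^{-\Omega(n)}$. Drawing $c_t$ leaves all frequencies unchanged and multiplies by a quadratic phase. Consider the largest lag $h$ that carries a nonzero frequency. The oldest element $c_{t-h}$ enters this phase only through a term $\beta c_{t-h}c_t$. If $\beta\ne0$, the step gains exactly $q^{-1/2}$, whatever happens at smaller lags.

\parhead{Choosing the lags.}
Each additional lag costs a factor $q^{1/2}$ in the analysis, since one more past element must be remembered. So we cannot afford a separate lag for each entry of a register. Instead, a group of $d$ entries shares one lag and uses Reed--Solomon coefficients, which makes $\beta$ vanish at no more than $d-1$ times. The group sizes grow geometrically. Then each register needs only $P=O(\log n)$ lags, and a large group is the first one with nonzero frequency only if many earlier entries have frequency zero.

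\parhead{The schedule.}
The level-$i$ schedule runs the level-$(i-1)$ schedule, reads register $i$, and runs the level-$(i-1)$ schedule again. Register $i$ has larger lags than all earlier registers. Let $\nu_i$ be the factor by which level $i$ falls short of the ideal decay. If register $i$ has nonzero frequency in one half, then that half consists almost entirely of Hadamard steps and does not pay $\nu_{i-1}$. If it has frequency zero in both halves, then we pay $\nu_{i-1}^2$, but we gain from the read. For a constant $b$, this leads to
\[
  \nu_i\le q^{O(P)}\cdot\max\big\{q^{n/(2b)},\ \nu_{i-1},\ q^{-n/b}\nu_{i-1}^2\big\}.
\]
Once $n$ is a large enough multiple of $sP$, the loss grows by only $q^{O(P)}$ per level. We take $q=\Theta(L)$, so the initial contents of the registers cost $q^{sn}=2^{\widetilde O(\log^3L)}$. This is the overhead.

\parhead{Origin of the ingredients.}
Steering a walk with registers, and arguing separately about uniform and non-uniform registers, comes from \cite{BT11,TaS17}. The Gray-code order of the reads is taken from \cite{CC25}, and a recursion with one seed per level also appears in \cite{INW94}. The operator formulation is from \cite{JMRW25}. The norm bound for Hadamard matrices is Lindsey's lemma. Spaces of bilinear forms of high rank are classical \cite{DG75}, and Roth \cite{Rot91} built them by placing MDS codes on the diagonals of a matrix. What is new here is the use of such forms to update the registers, with lags ordered by level, together with the resulting recursion.

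\subsection{Organization}
Section~\ref{sec:codes} gives the construction and proves Theorems~\ref{thm:main} and~\ref{thm:operator}. Section~\ref{sec:expanders} applies Theorem~\ref{thm:operator} to Cayley graphs and general expanders, and describes the remaining gap to the GV bound.

\section{$\eps$-Balanced Codes with Small Overhead}\label{sec:codes}

\subsection{Ingredients and Notation}

We write binary codewords as vectors in $\{\pm1\}^m$, so that a linear code is a subgroup under coordinatewise multiplication. The \emph{bias} of $x$ is $|\E_j x_j|$. A linear code is $\eps$-balanced exactly when every codeword other than the all-ones vector has bias at most $\eps$.

\parhead{Base code and expander.}
We use two published results.

\begin{fact}[\cite{NN93,ABNNR92}]\label{fact:base}
For every $k$, one can construct in time $\poly(k)$ a $\frac12$-balanced linear code of dimension $k$ and block length $O(k)$.
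\end{fact}

\begin{fact}[Margulis, Gabber--Galil; see {\cite[Theorem 8.2]{HLW06}}]\label{fact:expander}
For every $a\ge2$, there are eight explicit affine permutations of $(\mathbb Z/a\mathbb Z)^2$, closed under inversion, such that the sum of their permutation matrices has second largest eigenvalue at most $5\sqrt2$.
\end{fact}

Adding eight copies of the identity gives $16$ permutations whose average has norm less than $0.95$ on the orthogonal complement of the constants.

\parhead{Hilbert spaces and characters.}
All Hilbert spaces are finite-dimensional, and a \emph{contraction} is an operator of norm at most $1$. For a finite set $\Omega$, let $L^2(\Omega;\calK)$ be the space of functions $f:\Omega\to\calK$ with $\norm f^2=\E_{x\in\Omega}\norm{f(x)}^2$. We write $\iota:\calK\to L^2(\Omega;\calK)$ for the isometric embedding as constant functions. Its adjoint $\iota^*$ takes the average.

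Let $\F=\F_q$, where $q$ is a power of $2$, and let $\psi(y)=(-1)^{\mathrm{Tr}(y)}$. Every $f\in L^2(\F^j;\calK)$ has an expansion $f(x)=\sum_{\chi\in\F^j}\psi(\chi\cdot x)\hat f(\chi)$, with $\norm f^2=\sum_\chi\lVert\hat f(\chi)\rVert^2$. Intervals $(t_0,t_1]$ consist of integers and may be empty.

\parhead{Walk operators.}
Let $X_1,\dots,X_m$ be contractions on $\calH$. A \emph{walk operator} on $L^2([M];\calH)$ is specified by a permutation $\pi$ of $[M]$ and words $w(v)$ over $[m]$, one for each $v\in[M]$, all of the same length. It acts by
\[
  (Vf)(\pi(v))=X_{w(v)}f(v).
\]
Walk operators are contractions. A product of walk operators is a walk operator, obtained by composing the permutations and concatenating the words along the way. Also,
\begin{equation}\label{eq:compress}
  \iota^*V\iota=\E_{v\in[M]}X_{w(v)}.
\end{equation}
The following lemma is the standard expander-walk estimate (see \cite{Bog12,TaS17,JMRW25}). It reduces the problem to an alphabet of constant size.

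\begin{lemma}\label{lem:gates}
Fix $\lambda_0\in(0,1)$. There is a constant integer $b\ge2$ such that, for every $m$, there are $M=O(m)$ and walk operators $V(y)$, $y\in\{0,1\}^b$, with words of a common constant length, for which
\[
  \Big\lVert\E_jX_j\Big\rVert\le\lambda_0\quad\Longrightarrow\quad\Big\lVert\E_yV(y)\Big\rVert\le\frac12 .
\]
Their permutations and words do not depend on the $X_j$, and can be evaluated in time $\poly(\log m)$.
\end{lemma}

\begin{proof}
Let $\delta=(1-\lambda_0)/4$, and let $M$ be the least perfect square that is at least $m/\delta$. For $v\in[M]$, let $j(v)\in[m]$ be congruent to $v$ modulo $m$. Define $(Df)(v)=X_{j(v)}f(v)$ and $\Pi=\iota\iota^*$. All but fewer than $m\le\delta M$ values of $v$ lie in complete blocks of $m$ consecutive integers. Hence $\norm{\Pi D\Pi}=\norm{\E_vX_{j(v)}}\le\lambda_0+\delta$.

A constant power of the expander above gives $2^{b_0}$ permutation operators on $L^2([M];\calH)$ whose average $A$ satisfies $\norm{A-\Pi}\le\delta$. Since
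\[
  ADA=\Pi D\Pi+(A-\Pi)D\Pi+AD(A-\Pi),
\]
we have $\norm{ADA}\le\lambda_0+3\delta=1-\delta$. Choose a constant $\kappa$ with $(1-\delta)^\kappa\le\frac12$, and put $b=2b_0\kappa$. Define $V(y)$ by writing out $(ADA)^\kappa$ and replacing its $2\kappa$ copies of $A$ by the permutations that $y$ selects. Then $\E_yV(y)=(ADA)^\kappa$.
\end{proof}

\subsection{The Construction}

Let $b$ be the constant from Lemma~\ref{lem:gates}. Fix integers $s\ge2$ and $1\le\ell\le2^s$, and set
\[
  u=\lceil s/b\rceil,\qquad q=2^{bu}.
\]
Then $q\ge\max\{4,\ell\}$, so we can fix distinct elements $z_1,\dots,z_\ell\in\F$.

\parhead{Registers.}
Let $J$ be the least positive integer with $2^J-1\ge4bsJ$, and let $P=bJ$. A register consists of $P$ \emph{groups} of field elements. Group $p$ has $d_p=2^{\lfloor(p-1)/b\rfloor}$ entries, so there are $b$ groups of each size $1,2,4,\dots,2^{J-1}$. For $1\le p\le P+1$, let $\sigma_p=d_1+\dots+d_{p-1}$. The length of a register is $n=\sigma_{P+1}=b(2^J-1)$.

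\begin{observation}\label{obs:sizes}
We have $d_p-1\le\sigma_p/b$ for every $p\in[P]$, and $n\ge4bsP$. Moreover, $P=O(\log s)$ and $n=O(s\log s)$.
\end{observation}

\begin{proof}
If $d_p=2^e$, then group $p$ is preceded by $b$ groups of each size $1,\dots,2^{e-1}$, so $\sigma_p\ge b(2^e-1)$. Next, $n\ge4b^2sJ=4bsP$. Finally, the minimality of $J$ gives $2^J\le8bsJ$, so $J=O(\log s)$ and $2^J=O(s\log s)$.
\end{proof}

\begin{definition}[The machine]
The machine has registers $r_1,\dots,r_s\in\F^n$. The entries of $r_i$ are denoted $r_i[p,e]$, for $p\in[P]$ and $0\le e<d_p$, and are ordered lexicographically. Group $p$ of register $i$ has \emph{lag}
\[
  h(i,p)=iP+1-p .
\]
A \emph{seed} consists of initial register contents $r\in(\F^n)^s$ and \emph{digits} $c_t\in\F$ for $t\in(-sP,\ell]$. There are two kinds of instruction.
\begin{itemize}
\item $\tick(t)$ adds $z_t^{\,e}\,c_{t-h(i,p)}\,c_t$ to $r_i[p,e]$, for all $i,p,e$. Here $z^0=1$ for all $z\in\F$.
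\item $\rd(i)$ outputs the $n$ entries of $r_i$ in order, and leaves the registers unchanged.
\end{itemize}
\end{definition}

The lags of register $i$ lie in $((i-1)P,\,iP]$, and earlier groups have larger lags.

\begin{definition}[The schedule]
Let $I\subseteq(0,\ell]$ be an interval with $|I|\le2^i$. For $i=0$, the schedule $\calS_0(I)$ is $\tick(t)$ if $I=\{t\}$, and is empty if $I$ is empty. For $i\ge1$, let $I'$ consist of the first $\lceil|I|/2\rceil$ elements of $I$, let $I''$ be the rest, and set
\[
  \calS_i(I)=\calS_{i-1}(I'),\ \ \rd(i),\ \ \calS_{i-1}(I'').
\]
\end{definition}

For example, $\calS_2((0,4])$ is
\[
  \tick(1),\ \rd(1),\ \tick(2),\ \rd(2),\ \tick(3),\ \rd(1),\ \tick(4).
\]
On seed $(r,c)$, the machine executes $\calS_s((0,\ell])$. It outputs $N=(2^s-1)n$ field elements, which we call $y_1,\dots,y_N$.

\parhead{The words.}
Identify $\F$ with $(\{0,1\}^b)^u$. For $y=(y^{(1)},\dots,y^{(u)})\in\F$, let $U(y)=V(y^{(u)})\cdots V(y^{(1)})$. Whenever $\norm{\E_jX_j}\le\lambda_0$, Lemma~\ref{lem:gates} gives
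\begin{equation}\label{eq:U}
  \Big\lVert\E_{y\in\F}U(y)\Big\rVert\le2^{-u}=q^{-1/b}.
\end{equation}
For each seed $(r,c)$, the product $U(y_N)\cdots U(y_1)$ is a walk operator. We define $\calW$ to be the multiset of its words $w(v)$, over all seeds and all $v\in[M]$. Thus
\begin{equation}\label{eq:count}
  |\calW|=M\cdot q^{\ell+sP+sn}.
\end{equation}

\subsection{Analyzing the Construction}

The main lemma says that each of the $\ell$ ticks gains a full factor $q^{-1/2}$, up to a single loss of $q^{n/b}$.

\begin{lemma}\label{lem:key}
Let $U(y)$, $y\in\F$, be any contractions on a Hilbert space $\calK_0$ that satisfy \eqref{eq:U}. Then, for a uniformly random seed,
\[
  \Big\lVert\E_{r,c}\,U(y_N)\cdots U(y_1)\Big\rVert\le q^{\,n/b-\ell/2}.
\]
\end{lemma}

We deduce both theorems from this lemma before proving it.

\begin{proof}[Proof of Theorem~\ref{thm:operator}]
Let $s\ge2$ be the least integer with $2^s\ge2L+2n/b+1$, where $n$ is the register length for that value of $s$. Since $n=O(s\log s)$, we have $s\le\log L+O(1)$. Set
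\[
  \ell=\left\lceil\frac{2L}{\log q}+\frac{2n}{b}\right\rceil\le2^s .
\]
By \eqref{eq:compress} and Lemma~\ref{lem:key},
\[
  \Big\lVert\E_{w\in\calW}X_w\Big\rVert
  =\Big\lVert\iota^*\Big(\E_{r,c}U(y_N)\cdots U(y_1)\Big)\iota\Big\rVert
  \le q^{\,n/b-\ell/2}\le2^{-L}=\eps .
\]
By \eqref{eq:count}, Observation~\ref{obs:sizes} and the bound $\log q\le s+b$,
\[
  |\calW|\le M\cdot\eps^{-2}\cdot q^{\,1+2n/b+sP+sn}
  \le\frac{m}{\eps^2}\cdot2^{O(s^3\log s)}
  \le\frac{m}{\eps^2}\cdot2^{O(\Lambda(\eps))}.
\]
The words have length $T=O(Nu)=O(Ls^2\log s)$. Since $q=O(L)$, the field can be constructed by exhaustive search in time $\poly(L)$. Given $(r,c,v)$, we compute the corresponding word by running the machine and following the walk from $v$. This takes time $\poly(\log m,L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\calC_0\subseteq\{\pm1\}^m$ be the code of Fact~\ref{fact:base}, with $m=O(k)$. Take $\calW$ from Theorem~\ref{thm:operator} with $\lambda_0=\frac12$, and define $F:\calC_0\to\{\pm1\}^{\calW}$ by
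\[
  F(x)_w=x_{w_1}x_{w_2}\cdots x_{w_T}.
\]
The map $F$ is a group homomorphism, so its image is a linear code. If $x\in\calC_0$ is not the all-ones vector, then Theorem~\ref{thm:operator}, applied to the scalars $X_j=x_j$, shows that $F(x)$ has bias at most $\eps<1$. Hence $F$ is injective and its image is $\eps$-balanced. The rate is $k/|\calW|\ge\eps^2\cdot2^{-O(\Lambda(\eps))}$. Applying $F$ to a basis of $\calC_0$ gives a generator matrix in time $\poly(k,1/\eps)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

We first express the machine as a product of operators. For $0\le i\le s$, let
\[
  \calK_i=L^2\big((\F^n)^i;\calK_0\big)
\]
be the space of functions of the first $i$ registers. For $i\ge1$, we identify it with $L^2(\F^n;\calK_{i-1})$, where the outer variable is $r_i$. Given the digits $c$, the instructions act on $\calK_i$ as follows.
\begin{itemize}
\item $\tick(t)$ acts by the translation $f(r)\mapsto f(r-\Delta_t(c))$, where $\Delta_t(c)$ is the vector that the tick adds to the first $i$ registers. For $i=0$ this is the identity.
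\item $\rd(j)$, for $j\le i$, acts by the contraction $(R_jf)(r)=U(x_n)\cdots U(x_1)f(r)$, where $x_1,\dots,x_n$ are the entries of $r_j$.
\end{itemize}
Let $\Phi_i^I(c)$ be the product of these operators on $\calK_i$ along $\calS_i(I)$, with later instructions on the left.

Fix $c$, and apply the instructions of $\calS_s((0,\ell])$ in turn to a constant function $\iota\xi$. At each stage, the value at $r$ is obtained from $\xi$ by applying $U$ of each symbol output so far, in the unique run whose registers currently hold $r$. The current contents are a translate of the initial contents. So averaging over them gives
\begin{equation}\label{eq:machine}
  \E_{r,c}\,U(y_N)\cdots U(y_1)=\iota^*\Big(\E_c\Phi_s^{(0,\ell]}(c)\Big)\iota .
\end{equation}

Consecutive parts of the schedule share digits, so the expectation over $c$ does not factor. To handle this, we keep a window of recent digits as part of the state.

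\begin{definition}[Window norm]
Let $I=(t_0,t_1]$ and $h\ge0$. An \emph{$h$-local operator on $I$} is a function $\Phi$ of the digits $c_{(t_0-h,t_1]}$ whose values are operators on a Hilbert space $\calK$. Its \emph{transfer operator} $\calT_h[\Phi]$ on $L^2(\F^h;\calK)$ is defined by
\[
  (\calT_h[\Phi]f)(x)=\E_c\Big[\Phi(c)\,f\big(c_{(t_0-h,t_0]}\big)\ \Big|\ c_{(t_1-h,t_1]}=x\Big].
\]
Equivalently, for all $f,g\in L^2(\F^h;\calK)$,
\begin{equation}\label{eq:form}
  \langle g,\calT_h[\Phi]f\rangle=\E_c\big\langle g\big(c_{(t_1-h,t_1]}\big),\ \Phi(c)\,f\big(c_{(t_0-h,t_0]}\big)\big\rangle .
\end{equation}
Its \emph{window norm} is
\[
  \norm\Phi_h=\max_{\alpha\in\F^{(t_0-h,t_1]}}\ \big\lVert\calT_h[\psi(\alpha\cdot c)\,\Phi]\big\rVert .
\]
\end{definition}

The operator $\Phi_i^I$ is $iP$-local on $I$. We regard a read as an operator on an empty interval, and its transfer operator is then the same read applied pointwise.

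\begin{observation}\label{obs:window}
We have $\norm{\E_c\Phi(c)}\le\norm\Phi_h\le\max_c\norm{\Phi(c)}$. If $\Phi'$ and $\Phi''$ are $h$-local on $(t_0,t_1]$ and $(t_1,t_2]$ respectively, then on $(t_0,t_2]$ we have
\[
  \calT_h[\Phi''\Phi']=\calT_h[\Phi'']\,\calT_h[\Phi']
  \qquad\text{and}\qquad
  \norm{\Phi''\Phi'}_h\le\norm{\Phi''}_h\norm{\Phi'}_h .
\]
\end{observation}

\begin{proof}
For the lower bound, take $\alpha=0$ and constant $f,g$ in \eqref{eq:form}. The upper bound is Cauchy--Schwarz.

For the product formula, first condition on $c_{(t_1-h,t_2]}$. This determines $\Phi''$ and the final window. The vector $\Phi'(c)f(c_{(t_0-h,t_0]})$ does not involve any digit after $t_1$, so its conditional expectation is $(\calT_h[\Phi']f)(c_{(t_1-h,t_1]})$. The formula follows. The last inequality holds because a linear phase on $(t_0-h,t_2]$ is a product of linear phases on $(t_0-h,t_1]$ and $(t_1,t_2]$.
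\end{proof}

Define
\[
  \nu_i=q^{\,n/(2b)+2Pi}.
\]
Since $n\ge4bsP$, we have
\begin{equation}\label{eq:nu}
  q^{n/(2b)}\le\nu_i\le q^{n/b}\qquad\text{for }0\le i\le s.
\end{equation}

\begin{lemma}\label{lem:induction}
For $0\le i\le s$ and every interval $I\subseteq(0,\ell]$ with $|I|\le2^i$,
\[
  \norm{\Phi_i^I}_{iP}\le\nu_i\,q^{-|I|/2}.
\]
\end{lemma}

Lemma~\ref{lem:key} follows from the case $i=s$, together with \eqref{eq:machine}, Observation~\ref{obs:window} and \eqref{eq:nu}. The rest of this section proves Lemma~\ref{lem:induction}.

\subsubsection*{Two estimates for the window norm}

The first estimate is the source of the lossless decay.

\begin{lemma}[Hadamard step]\label{lem:hadamard}
Let $h\ge1$ and $\beta\in\F\setminus\{0\}$. On the interval $\{t\}$, let
\[
  \Phi(c)=\psi(\beta c_{t-h}c_t)\cdot W(c_{t-h+1},\dots,c_t),
\]
where every value of $W$ is a contraction. Then $\norm\Phi_h\le q^{-1/2}$.
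\end{lemma}

\begin{proof}
In a linear phase, the factor involving $c_{t-h}$ can be absorbed into the input function $f$, and all other factors into $W$. So it suffices to bound $\calT_h[\Phi]$. Write $x=(c_{t-h+1},\dots,c_{t-1})$ and $f_x(a)=f(a,x)$. Then
\[
  (\calT_h[\Phi]f)(x,c_t)=W(x,c_t)\E_{a\in\F}\psi(\beta ac_t)f_x(a)=W(x,c_t)\,\hat f_x(\beta c_t).
\]
As $c_t$ ranges over $\F$, so does $\beta c_t$. By Parseval's identity,
\[
  \norm{\calT_h[\Phi]f}^2\le\E_x\frac1q\sum_{\chi\in\F}\lVert\hat f_x(\chi)\rVert^2=\frac1q\norm f^2.\qedhere
\]
\end{proof}

The second estimate bounds the cost of remembering more digits. It is the reason for including linear phases in the definition of the norm.

\begin{lemma}[Widening the window]\label{lem:widen}
If $\Phi$ is $h$-local on $(t_0,t_1]$ and $j\ge0$, then $\norm\Phi_{h+j}\le q^{j/2}\norm\Phi_h$.
\end{lemma}

\begin{proof}
Fix $\alpha\in\F^{(t_0-h-j,t_1]}$. Let $f$ be a function of $c_{(t_0-h-j,t_0]}$ and $g$ a function of $c_{(t_1-h-j,t_1]}$. Expand $g$ in its $j$ oldest digits:
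\[
  g=\sum_{\eta\in\F^{(t_1-h-j,\,t_1-h]}}\psi(\eta\cdot c)\,g_\eta\big(c_{(t_1-h,t_1]}\big),
  \qquad\sum_\eta\norm{g_\eta}^2=\norm g^2 .
\]
For each $\eta$, write $\psi(\alpha\cdot c)\psi(\eta\cdot c)=\psi(\gamma_\eta\cdot c)\psi(\alpha_\eta\cdot c)$, where $\gamma_\eta$ is supported on $(t_0-h-j,t_0-h]$ and $\alpha_\eta$ is supported on $(t_0-h,t_1]$.

The digits in $(t_0-h-j,t_0-h]$ occur neither in $\Phi$ nor in $g_\eta$, because $t_1\ge t_0$. Let $f_\eta$ be the average of $\psi(\gamma_\eta\cdot c)f$ over these digits. It is a function of $c_{(t_0-h,t_0]}$ with $\norm{f_\eta}\le\norm f$. By \eqref{eq:form} and Cauchy--Schwarz,
\begin{align*}
  \big|\langle g,\calT_{h+j}[\psi(\alpha\cdot c)\Phi]f\rangle\big|
  &=\Big|\sum_\eta\langle g_\eta,\calT_h[\psi(\alpha_\eta\cdot c)\Phi]f_\eta\rangle\Big|\\
  &\le\norm\Phi_h\norm f\sum_\eta\norm{g_\eta}
  \le q^{j/2}\norm\Phi_h\norm f\norm g.\qedhere
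\end{align*}
\end{proof}

\subsubsection*{The effect of one register}

Fix $i\in[s]$. The Fourier expansion in $r_i$ gives an orthogonal decomposition
\[
  \calK_i=\bigoplus_{\chi\in\F^n}\psi(\chi\cdot r_i)\,\calK_{i-1}.
\]
Index the entries of $\chi$ in the same way as those of a register. The \emph{class} of a nonzero $\chi$ is the first group $p$ on which it is nonzero, and the class of $\chi=0$ is $P+1$. Thus a frequency of class $p$ vanishes on its first $\sigma_p$ entries. Let $\Pi_p$ be the projection onto the frequencies of class $p$.

Let $|I|\le2^{i-1}$, and let $\Psi^I(c)$ be the operator by which $\calS_{i-1}(I)$ acts on $\calK_i$. This schedule never reads register $i$, and only translates it. Therefore $\Psi^I$ is block diagonal in $\chi$, and its $\chi$-block is
\begin{equation}\label{eq:block}
  \Psi_\chi^I(c)=\psi\Big(\sum_{t\in I}\sum_{p=1}^P\beta_p(z_t)\,c_{t-h(i,p)}\,c_t\Big)\cdot\Phi_{i-1}^I(c),
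  \qquad\text{where }\ \beta_p(Z)=\sum_{e=0}^{d_p-1}\chi[p,e]\,Z^e .
\end{equation}
In particular, $\Psi_0^I=\Phi_{i-1}^I$. We can bound all the other blocks without using induction.

\begin{lemma}\label{lem:nonzero}
If $\chi$ has class $p\le P$, then $\norm{\Psi_\chi^I}_{iP}\le q^{P/2}\cdot q^{\sigma_p/(2b)}\cdot q^{-|I|/2}$.
\end{lemma}

\begin{proof}
Let $h=h(i,p)$. The groups before $p$ contribute nothing to \eqref{eq:block}. The groups after $p$ have lags smaller than $h$, and so do all groups of registers $1,\dots,i-1$. Hence $\Psi_\chi^I$ is $h$-local.

Distribute the scalar phase in \eqref{eq:block} among the ticks. Then $\Psi_\chi^I$ is a product, in schedule order, of reads and of one factor for each $t\in I$. The reads are contractions that do not depend on $c$. The factor for $t$ has the form
\[
  \psi\big(\beta_p(z_t)\,c_{t-h}c_t\big)\cdot W_t(c_{t-h+1},\dots,c_t),
\]
where $W_t$ is the translation of the first $i-1$ registers, multiplied by the phases from the groups after $p$.

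The polynomial $\beta_p$ is nonzero and has degree at most $d_p-1\le\sigma_p/b$. Since the $z_t$ are distinct, Lemma~\ref{lem:hadamard} applies to all but at most $\sigma_p/b$ of the ticks. Every other factor has window norm at most $1$. Observation~\ref{obs:window} now gives
\[
  \norm{\Psi_\chi^I}_h\le q^{-(|I|-\sigma_p/b)/2}.
\]
Finally, apply Lemma~\ref{lem:widen} with $j=iP-h=p-1\le P$.
\end{proof}

A read gains from every leading entry whose frequency is zero both before and after it.

\begin{lemma}\label{lem:read}
For all $p,p'\in[P+1]$, we have $\norm{\Pi_pR_i\Pi_{p'}}\le q^{-\min\{\sigma_p,\sigma_{p'}\}/b}$.
\end{lemma}

\begin{proof}
Let $\sigma=\min\{\sigma_p,\sigma_{p'}\}$, and let $x_1,\dots,x_n$ be the entries of $r_i$. Let $Z$ be the projection on $\calK_i$ that averages over $x_1,\dots,x_\sigma$. Then $\Pi_p=\Pi_pZ$ and $\Pi_{p'}=Z\Pi_{p'}$, so it suffices to bound $ZR_iZ$. If $f$ does not depend on $x_1,\dots,x_\sigma$, then
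\[
  (ZR_if)(r)=U(x_n)\cdots U(x_{\sigma+1})\Big(\E_{y\in\F}U(y)\Big)^{\sigma}f(r).
\]
By \eqref{eq:U}, this vector has norm at most $q^{-\sigma/b}\norm{f(r)}$.
\end{proof}

\subsubsection*{Proof of Lemma~\ref{lem:induction}: combining the two halves}

\begin{proof}[Proof of Lemma~\ref{lem:induction}]
We use induction on $i$. For $i=0$, the operator $\Phi_0^I$ is the identity and $|I|\le1$. The bound holds because $\nu_0\ge q^{1/2}$.

Let $i\ge1$, and split $I$ into $I'$ and $I''$ as in the schedule, so that $\Phi_i^I=\Psi^{I''}R_i\Psi^{I'}$. Fix a linear phase $\psi(\alpha\cdot c)$. Write $\alpha=\alpha'+\alpha''$, where $\alpha''$ is the part supported on $I''$. By Observation~\ref{obs:window},
\[
  \calT_{iP}\big[\psi(\alpha\cdot c)\Phi_i^I\big]=B''R_iB',
\]
where $B'=\calT_{iP}[\psi(\alpha'\cdot c)\Psi^{I'}]$ and $B''=\calT_{iP}[\psi(\alpha''\cdot c)\Psi^{I''}]$. Here $R_i$ and the projections $\Pi_p$ act pointwise on $L^2(\F^{iP};\calK_i)$, which does not change any operator norms.

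Both $B'$ and $B''$ are block diagonal in $\chi$. Define
\[
  \theta_p=q^{\sigma_p/(2b)}\quad\text{for }p\le P,\qquad\theta_{P+1}=\nu_{i-1}.
\]
Then for every $p\in[P+1]$,
\[
  \norm{\Pi_pB'}\le q^{P/2}\,\theta_p\,q^{-|I'|/2}
  \qquad\text{and}\qquad
  \norm{B''\Pi_p}\le q^{P/2}\,\theta_p\,q^{-|I''|/2}.
\]
For $p\le P$, this is Lemma~\ref{lem:nonzero}. For $p=P+1$, the only block is $\chi=0$, and the bound follows from the inductive hypothesis and Lemma~\ref{lem:widen} with $j=P$.

Insert $\sum_p\Pi_p$ on both sides of $R_i$ and apply Lemma~\ref{lem:read}:
\begin{align*}
  \norm{B''R_iB'}
  &\le\sum_{p,p'=1}^{P+1}\norm{B''\Pi_p}\,\norm{\Pi_pR_i\Pi_{p'}}\,\norm{\Pi_{p'}B'}\\
  &\le q^{P-|I|/2}\sum_{p,p'=1}^{P+1}\theta_p\,\theta_{p'}\,q^{-\min\{\sigma_p,\sigma_{p'}\}/b}.
\end{align*}
Using \eqref{eq:nu}, we check that every term of the last sum is at most $\nu_{i-1}$.
\begin{itemize}
\item If $p,p'\le P$, the term is $q^{|\sigma_p-\sigma_{p'}|/(2b)}\le q^{n/(2b)}\le\nu_{i-1}$.
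\item If $p\le P$ and $p'=P+1$, the term is $\nu_{i-1}\,q^{-\sigma_p/(2b)}\le\nu_{i-1}$. The opposite case is symmetric.
\item If $p=p'=P+1$, the term is $\nu_{i-1}^2\,q^{-n/b}\le\nu_{i-1}$.
\end{itemize}
There are $(P+1)^2\le4^P\le q^P$ terms. Hence
\[
  \norm{B''R_iB'}\le q^{2P}\,\nu_{i-1}\,q^{-|I|/2}=\nu_i\,q^{-|I|/2}.
\]
Taking the maximum over $\alpha$ completes the induction.
\end{proof}

\section{Almost-Ramanujan Expanders}\label{sec:expanders}

The words in Theorem~\ref{thm:operator} do not depend on the operators or on their dimension. We can therefore use the reductions of \cite{JMRW25} to amplify expanders. We record two consequences, which replace the factor $\lambda^{-o(1)}$ in the first two main theorems of that paper by $2^{O(\Lambda(\lambda))}$.

A regular multigraph is a \emph{$\lambda$-expander} if its normalized adjacency matrix has norm at most $\lambda$ on the orthogonal complement of the constants. In this section, $\lambda_0<1$ is a constant and $0<\lambda\le2^{-16}$.

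\subsection{Cayley Graphs}

\begin{corollary}
Let $G$ be a finite group, and let $S$ be a symmetric multiset in $G$ whose Cayley graph is a $\lambda_0$-expander. Then there is a symmetric multiset $S'$ with
\[
  |S'|\le\frac{|S|}{\lambda^2}\cdot2^{O(\Lambda(\lambda))}
\]
whose Cayley graph is a $\lambda$-expander. It can be computed with $\poly(|S|,1/\lambda)$ group operations.
\end{corollary}

\begin{proof}
Write $S=\{g_1,\dots,g_m\}$. Let $X_j$ be the action of $g_j$ in the left regular representation, restricted to functions of mean zero. Take $\calW$ from Theorem~\ref{thm:operator} with $\eps=\lambda$. Let $S'$ consist of the products $g_{w_T}\cdots g_{w_1}$ for $w\in\calW$, together with their inverses. On functions of mean zero, the normalized adjacency operator for $S'$ is $\frac12(B+B^*)$, where $B=\E_wX_w$. Its norm is at most $\lambda$.
\end{proof}

\subsection{General Graphs}

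\begin{corollary}
Given a $d$-regular $\lambda_0$-expander $H$, one can construct a $\lambda$-expander on the same vertex set with degree at most $d\lambda^{-2}\cdot2^{O(\Lambda(\lambda))}$, in time polynomial in $1/\lambda$ and the size of $H$. Each of its edges corresponds to a walk in $H$ of length $\log\frac1\lambda\cdot\poly(\log\log\frac1\lambda)$.
\end{corollary}

\begin{proof}
By K\H{o}nig's theorem, the adjacency matrix of $H$ is a sum of $d$ permutation matrices, and these can be found in polynomial time. Apply Theorem~\ref{thm:operator} to their restrictions to vectors of mean zero. Each word $w\in\calW$ gives a permutation that moves every vertex along a walk of length $T$ in $H$. As in the previous proof, these permutations and their inverses define a $\lambda$-expander of degree $2|\calW|$.
\end{proof}

\subsection{The Remaining Gap}

Theorem~\ref{thm:main} does not reach the GV bound, and its overhead is still larger than any fixed power of $\log\frac1\eps$. The exponent $3$ comes from three factors of about $\log L$ each. There are that many registers. Each register needs roughly that many entries, in order to pay for the lags of the levels below it. Each entry has that many bits, so that the points $z_t$ can be distinct. We leave open whether explicit codes can achieve rate $\eps^2/\poly(\log\frac1\eps)$, or rate $\Omega(\eps^2)$.

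\begin{thebibliography}{ABNNR92}

\bibitem[ABNNR92]{ABNNR92}
N.~Alon, J.~Bruck, J.~Naor, M.~Naor, and R.~M. Roth.
Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs.
\emph{IEEE Transactions on Information Theory}, 38(2), 1992.

\bibitem[AGHP92]{AGHP92}
N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures \& Algorithms}, 3(3), 1992.

\bibitem[BD22]{BD22}
G.~Blanc and D.~Doron.
New near-linear time decodable codes closer to the GV bound.
In \emph{CCC}, 2022.

\bibitem[Bog12]{Bog12}
A.~Bogdanov.
A different way to improve the bias via expanders.
Lecture notes, 2012.

\bibitem[BT11]{BT11}
A.~Ben-Aroya and A.~Ta-Shma.
A combinatorial construction of almost-Ramanujan graphs using the zig-zag product.
\emph{SIAM Journal on Computing}, 40(2), 2011.

\bibitem[CC25]{CC25}
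G.~Cohen and I.~Cohen.
Wide replacement products meet Gray codes: Toward optimal small-bias sets.
ECCC TR25-179, 2025. Also in \emph{CCC}, 2026.

\bibitem[DG75]{DG75}
P.~Delsarte and J.-M. Goethals.
Alternating bilinear forms over $GF(q)$.
\emph{Journal of Combinatorial Theory, Series A}, 19(1), 1975.

\bibitem[HLW06]{HLW06}
S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications.
\emph{Bulletin of the American Mathematical Society}, 43(4), 2006.

\bibitem[HMZ26]{HMZ26}
J.-T. Hsieh, S.~Mohanty, and R.~Y. Zhang.
Explicit almost-optimal $\eps$-balanced codes via free expander walks.
arXiv:2601.12606, 2026.

\bibitem[INW94]{INW94}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson.
Pseudorandomness for network algorithms.
In \emph{STOC}, 1994.

\bibitem[JMRW25]{JMRW25}
F.~G. Jeronimo, T.~Mittal, S.~Roy, and A.~Wigderson.
Almost-Ramanujan expanders from arbitrary expanders via operator amplification.
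\emph{SIAM Journal on Computing}, 2025. arXiv:2209.07024.

\bibitem[MRRW77]{MRRW77}
R.~McEliece, E.~Rodemich, H.~Rumsey, and L.~Welch.
New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities.
\emph{IEEE Transactions on Information Theory}, 23(2), 1977.

\bibitem[NN93]{NN93}
J.~Naor and M.~Naor.
Small-bias probability spaces: Efficient constructions and applications.
\emph{SIAM Journal on Computing}, 22(4), 1993.

\bibitem[Rot91]{Rot91}
R.~M. Roth.
Maximum-rank array codes and their application to crisscross error correction.
\emph{IEEE Transactions on Information Theory}, 37(2), 1991.

\bibitem[TaS17]{TaS17}
A.~Ta-Shma.
Explicit, almost optimal, epsilon-balanced codes.
In \emph{STOC}, 2017.

\end{thebibliography}

\end{document}
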